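# Rich rotations with prescribed centres, isosceles triangles, and pinned distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elekes and Sharir bounded the number of rigid motions that map many points of a planar set $S$ into $S$, and Guth and Katz obtained the sharp bound. Both results concern the family of all $|S|^2$ Elekes–Sharir helices. We prove an essentially sharp bound for every subfamily of given maximum degree. Equivalently, $s$ points in the plane span at most $s^2\exp(O((\log s)^{3/4}))$ isosceles triangles. The exponent $2$ is optimal, and the previous bound was $O(s^{2.137})$. It follows that almost every point of $S$ determines at least $s\exp(-O((\log s)^{3/4}))$ distinct distances.

## 1. Introduction

Let $S$ be a set of $s\ge2$ points in the plane. As in [ES], a *rotation* is an orientation-preserving rigid motion $g$. Its multiplicity is $m(g)=\#\{a\in S: ga\in S\}$. This is the number of *helices* $h_{a,a'}=\{g:ga=a'\}$, with $(a,a')\in S^2$, that pass through $g$. Let $N_{\ge k}$ be the number of rotations with $m(g)\ge k$.

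### Previous results

Elekes and Sharir [ES] proved $N_{\ge3}=O(s^3)$ and, up to logarithms, $N_{\ge k}=O(s^3/k^{12/7})$ for $k\geq3$. Guth and Katz [GK] proved the conjectured bound $N_{\ge k}=O(s^3/k^2)$ for $k\ge2$, which is sharp for the grid. It gives $\sum_g m(g)(m(g)-1)=O(s^3\log s)$, and hence $\Omega(s/\log s)$ distinct distances.

Thus an average helix meets $O(s\log s)$ others. No comparable bound was known for the average over a sparse family of helices. The basic example is the family $\{h_{a,a}\}$, which describes the rotations centred at points of $S$. Its intersections with the full family are counted by
$$T(S)=\#\{(x,y,y')\in S^3:\ |x-y|=|x-y'|>0\}.$$
Apart from the $s(s-1)$ triples with $y=y'$, this counts isosceles triangles. The best known bound was $T(S)=O(s^{2.137})$, due to Pach and Tardos [PT]. After the disproof of the unit distance conjecture, Clemen, Führer and Roche-Newton [CFR] raised the possibility of sets with $s^{2+c}$ isosceles triangles.

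Let $D_a$ be the number of distinct nonzero distances from $a\in S$ to $S$. Katz and Tardos [KT] proved $\max_aD_a=\Omega(s^{0.8641})$. OpenAI [O] recently proved that, for each fixed $\delta>0$, all but $o(s)$ points have $D_a\ge s^{1-\delta}$. That theorem gives no rate. It also permits $o(s^2)$ exceptional pairs $(x,y)$, so it does not improve the bound on $T(S)$.

### New results

Put $\Phi(s)=\exp(C_0(\log s)^{3/4})=s^{o(1)}$, where $C_0$ is a suitable absolute constant.

**Theorem 1.** *Let $\mathcal C\subset S\times S$, and suppose that each point occurs at most $d$ times in each coordinate. Put $m_{\mathcal C}(g)=\#\{(a,a')\in\mathcal C:ga=a'\}$. Then*
$$\sum_g m_{\mathcal C}(g)\,(m(g)-1)\le d\,s^2\,\Phi(s).$$
*Hence, for $j\ge1$ and $k\ge2$, at most $2ds^2\Phi(s)/(jk)$ rotations have $m_{\mathcal C}(g)\ge j$ and $m(g)\ge k$. In particular, at most $2s^2\Phi(s)/k$ rotations of multiplicity at least $k$ are centred at points of $S$.*

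The case $\mathcal C=S\times S$, $j=k$ is the Guth–Katz bound up to the factor $\Phi$. For general $\mathcal C$, the results of [GK] and [PT] bound the sum by $O(\min\{s^3\log s,\ ds^{2.137}\})$. Theorem 1 gains a power of $s$ whenever $d\le s^{1-\delta}$.

The bound on the sum is sharp up to $\Phi$ for every $d\le s$: take a regular $s$-gon and any $d$-regular $\mathcal C$. The last assertion is sharp up to $\Phi$ for every $2\le k<s$: take $\lfloor (s-1)/k\rfloor$ generically rotated regular $k$-gons inscribed in one circle, together with the centre.

**Theorem 2.** $T(S)\le s^2\Phi(s)$.

**Corollary 3.** *For every $D$, at most $4D\Phi(s)$ points $a\in S$ have $D_a\le D$. In particular, at most $s^{1-\delta+o(1)}$ points have $D_a\le s^{1-\delta}$, and all but $4s/\Phi(s)$ points have $D_a\ge s/\Phi(s)^2$.*

We do not improve the unpinned bound $\Omega(s/\log s)$.

*Deduction of Theorem 1 and Corollary 3 from Theorem 2.* Let $n_a(r)$ be the number of points of $S$ at distance $r>0$ from $a$. Put $T_a=\sum_r n_a(r)^2$, so that $T(S)=\sum_aT_a$. Two ordered pairs of the same positive length determine a unique rotation. The sum in Theorem 1 therefore equals
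$$\sum_{(a,a')\in\mathcal C}\sum_r n_a(r)n_{a'}(r)\le\frac12\sum_{(a,a')\in\mathcal C}(T_a+T_{a'})\le d\,T(S).$$
By Cauchy–Schwarz, $D_aT_a\ge(s-1)^2$, so $\sum_a1/D_a\le4\Phi(s)$. ∎

### Method and credit

We use the arithmetic framework of [O]. The following ideas come from that paper:

- passing to an extremal configuration over a number field, and factoring the squared distance;
- reading the product formula as an identity for overlaps of cells, with large cells replaced by their complements;
- measuring errors against the total overlap;
- deriving a variance identity on distinct pairs, in the spirit of Gallagher's larger sieve [Ga].

Counting isosceles triangles by their perpendicular bisectors is standard; see, for example, [LP].

The argument of [O] works with a positive proportion of all pairs. A counterexample to Theorem 2 could be supported on a polynomially small proportion. We deal with this in two new steps. First, we apply the variance identity on each bisector, comparing the points on the line with the points reflected across it (Section 4). Second, we show that if the number of triangles grows with exponent above $2$, then at each place the absolute value of the bisector's slope is essentially determined by the apex (Section 5). The product formula then gives a contradiction (Section 6).

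The only outside results used are Tarski's transfer principle, the product formula, and Besicovitch's covering theorem. The last says that a finite family of closed discs in the plane has a subfamily of absolutely bounded overlap that covers all the centres.

## 2. An extremal counterexample

Fix $0<\varepsilon\le1/10$. Let $M$ be a sufficiently large absolute constant, and put
$$\eta=e^{-M/\varepsilon},\quad \theta=\eta^{\varepsilon/4}=e^{-M/4},\quad \gamma=\eta^{M/\varepsilon},\quad \tau=\gamma^7,\quad L=\lceil\gamma^{-M/\varepsilon}\rceil .$$
The constants in $O(\cdot)$ and $\ll$, and those called $C$, are absolute. In particular, they do not depend on $M$ or $\varepsilon$. We prove that every finite planar set satisfies
$$T(S)\le4L^2|S|^{2+\varepsilon}.\tag{1}$$
Since $L\le2\exp(M^3/\varepsilon^3)$, the choice $\varepsilon=(\log s)^{-1/4}$ gives Theorem 2 for large $s$. Bounded $s$ is absorbed into $C_0$.

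Suppose that $S$ violates (1). Distinctness of the points and equalities of distances are polynomial conditions over $\mathbb Q$. By Tarski's principle, we may assume that the coordinates are real algebraic numbers.

For $Q\subset S$ and a line $\ell$, let $X_\ell(Q)=Q\cap\ell$. Let $Y_\ell(Q)$ be the set of points of $Q\setminus\ell$ whose mirror image in $\ell$ lies in $Q$. Then
$$T(Q)=|Q|(|Q|-1)+\sum_\ell|X_\ell(Q)||Y_\ell(Q)|.$$
Define
$$T_L(Q)=\sum_\ell(|X_\ell(Q)|-L)_+\,(|Y_\ell(Q)|-L)_+.$$
Two points have one bisector and lie on one line. So $\sum_\ell|Y_\ell(Q)|$ and $\sum_\ell(|X_\ell(Q)|-L)_+$ are both at most $|Q|^2$, and
$$T(Q)\le T_L(Q)+3L|Q|^2.$$

Choose a nonempty $P\subset S$ maximizing $T_L(P)/|P|^{2+\varepsilon}$, and call the maximum $\Gamma$. Then $\Gamma\ge L^2$, so
$$T(Q)\le(1+3/L)\,\Gamma|Q|^{2+\varepsilon}\qquad(Q\subset P).$$
Write $n=|P|$, $X_\ell=X_\ell(P)$ and $Y_\ell=Y_\ell(P)$. Call $\ell$ *rich* if $|X_\ell|>L$ and $|Y_\ell|>L$. Rich lines exist, so $n>L$.

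Let $\mu,\alpha_\ell,\beta_\ell$ be the uniform probability measures on $P,X_\ell,Y_\ell$. We use two distributions on triples $(x,y,y')$.

- The law $q$ is uniform on the triples counted by $T(P)$. Let $F=\{a\in P:|a-x|=|y-x|\}$. Given $(x,F)$, the points $y,y'$ are independent and uniform on $F$.
- The law $p$ is $q$ conditioned on the event that $y\ne y'$ and the bisector $\ell$ of $y,y'$ is rich. Given $\ell$, the points $x,y$ are independent with laws $\alpha_\ell,\beta_\ell$, and $y'$ is the mirror image of $y$.

Both laws are symmetric in $y,y'$. The symbol $\mathbb E$ always denotes expectation under $p$.

The number $N$ of triples in the support of $p$ satisfies $\Gamma n^{2+\varepsilon}\le N\le T(P)$. Hence the conditioning event has probability at least $1-3/L$. In particular $p\le2q$. Also,
$$p(Q^3),\ q(Q^3)\le(1+3/L)\,\mu(Q)^{2+\varepsilon}\qquad(Q\subset P).\tag{2}$$
Both probabilities vanish if $|Q|\le1$.

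Put $\nu(Q)=p(x\in Q)+p(y\in Q)$. By maximality, deleting a point $a$ lowers $T_L(P)$ by at least $\Gamma n^{1+\varepsilon}$. By the definition of $T_L$, it lowers it by at most $N(p(x=a)+2p(y=a))$. Since $N\le2\Gamma n^{2+\varepsilon}$,
$$\mu\le4\nu.\tag{3}$$

For sets $U_x,V_x\subset P$ depending on $x$, conditioning on $(x,F)$ and applying Cauchy–Schwarz gives
$$q(y\in U_x,\ y'\in V_x)^2\le q(y,y'\in U_x)\,q(y,y'\in V_x).\tag{4}$$
Consequently, for $Q,Q'\subset P$,
$$\begin{aligned}
p(x,y\in Q)&\ll\mu(Q)^{1+\varepsilon/2},\\
p(y\in Q,\ y'\in Q')&\ll(\mu(Q)\mu(Q'))^{(1+\varepsilon)/2},\\
p(x\in Q)&\ll\mu(Q)^\varepsilon .
\end{aligned}\tag{5}$$
For the first bound, use (2) and (4) with $V_x=P$, taking $U_x=Q$ for $x\in Q$ and $U_x=\emptyset$ otherwise. For the others, partition $P$ into $O(1/\mu(Q))$ sets $P_i$ of size at most $|Q|$. Summing (2) over the sets $Q\cup P_i$ gives $q(y,y'\in Q)\ll\mu(Q)^{1+\varepsilon}$, and (4) then gives the second bound. Summing (2) over the sets $Q\cup P_i\cup P_j$ gives the third.

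## 3. Discs and the product formula

Let $K\subset\mathbb C$ be a number field containing $i$ and all coordinates of $P$. For $a=(a_1,a_2)$ put $z_a=a_1+ia_2$ and $w_a=a_1-ia_2$. Both maps are injective on $P$, and
$$|a-a'|^2=(z_a-z_{a'})(w_a-w_{a'}).$$

For each place $v$ of $K$, let $|\cdot|_v$ extend the standard absolute value on $\mathbb Q$, and put $\omega_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Put $\iota_v=1$ if $v$ is archimedean, in which case $K_v=\mathbb C$, and $\iota_v=0$ otherwise. Then $\sum_v\omega_v\iota_v=1$, and the product formula reads
$$\sum_v\omega_v\log|u|_v=0\qquad(u\in K^\times).$$

### A measure on discs

Let $D(c,t)\subset K_v$ be the closed disc with centre $c$ and radius $\rho=e^t$. We call $t\in\mathbb R$ its *level*.

At an archimedean place, give the space of discs the measure $\lambda_v=d^2c\,d\rho/(\pi\rho^3)$. At a finite place, regard the level as part of the data of a disc. There, let $\lambda_v$ be counting measure on the distinct discs of level $t$, integrated against $dt$.

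In both cases $\lambda_v$ is invariant under invertible affine maps of $K_v$, and has the following properties.

**(D1)** The discs that contain a given point and have level in an interval $I$ have measure $|I|$.

**(D2)** Given a disc $D$, the discs of at least its radius that meet $D$ without containing it have measure $O(\iota_v)$.

**(D3)** Fix $c$ and $t$. Outside a family of measure $O(\iota_v)$, the following holds for the discs containing $c$. Those of level less than $t$ lie in the open disc of level $t$ about $c$, and the others contain $D(c,t)$.

Property (D1) is immediate, as are (D2) and (D3) at finite places. At an archimedean place, let $D$ have radius $R$. The centres of the discs of radius $\rho$ in (D2) fill an area $O(R\rho)$, and $\int_R^\infty R\rho^{-2}d\rho=1$. For (D3), discard these discs for $D=D(c,t)$, and also the discs with level in $[t-\log2,t]$.

We use two copies of the space of discs, called *$z$-discs* and *$w$-discs*. For a $z$-disc $H$ and $a\in P$, we write $a\in H$ if $z_a\in H$, and similarly for $w$-discs. Thus each disc defines a subset of $P$, whose complement in $P$ we write as $H^c$. From now on $\lambda_v$ is the measure on both copies together, and $\Lambda=\sum_v\omega_v\lambda_v$.

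Consider an increasing property of subsets of $P$. Its *threshold* at $a$, in the coordinate $z$, is the least $t$ for which $D(z_a,t)$ has the property. The same definition applies to $w$. All thresholds used below are finite. From (D1) and (D3) we obtain:

**(D4)** If two increasing properties have thresholds $t_1,t_2$ at $a$ in one coordinate, then the discs of that coordinate that contain $a$ and have the first property but not the second have measure $(t_2-t_1)_++O(\iota_v)$.

### The total overlap

Call $H$ *light* if $\mu(H)<1/2$, and *heavy* otherwise. Put $H^*=H$ if $H$ is light and $H^*=H^c$ if it is heavy. Let $\mu_2(H)$ be the probability that two distinct random points of $P$ both lie in $H$. Define
$$W_v=\iota_v+\int_{\rm light}\mu_2(H)\,d\lambda_v+\int_{\rm heavy}\nu(H^c)\,d\lambda_v,$$
and
$$W=\sum_v\omega_vW_v=1+W_0+W_\infty,$$
where $W_0$ and $W_\infty$ come from the first and second integrals.

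These quantities are finite. Indeed, the discs containing at least two but not all points of $P$ have finite measure at each place, by (D1) and (D2). They have measure zero at every finite place where all coordinate differences are units.

If $H$ contains at least two points, then $\mu(H)^2\le2\mu_2(H)$. So (2) and (3) give, for $2/n\le b\le1/2$,
$$\lambda_v\{H:b\le\mu(H)\le1-b\}\ll b^{-2}W_v,\qquad \int_{\mu(H)<b}q(H^3)\,d\lambda_v\ll b^\varepsilon W_v.\tag{6}$$

Put
$$G(a,a')=\Lambda\{H\text{ light}:a,a'\in H\},\qquad J(a)=\Lambda\{H\text{ heavy}:a\notin H\}.$$
The next lemma is the overlap identity of [O], with discs in place of random grids.

**Lemma 4.** *There is a number $c_0\le W_0$ such that, for all distinct $a,a'\in P$,*
$$\Lambda\{H:a,a'\in H^*\}=c_0+J(a)+J(a'),\tag{7}$$
$$W_0\le G(a,a')+8W_\infty.\tag{8}$$

*Proof.* As $t\to\infty$, the $z$-discs of level at most $t$ containing $a$ and $a'$ have measure
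$$t-\log|z_a-z_{a'}|_v+c\,\iota_v+o(1),$$
where $c$ is absolute. This is clear at finite places. At an archimedean place the measure is $\int_0^{e^t}f(|z_a-z_{a'}|_v/\rho)\,d\rho/\rho$. Here $\pi f(u)$ is the area common to two unit discs whose centres are at distance $u$. The formula follows because $f(u)=1-O(u)$ and $f(u)=0$ for $u\ge2$.

Subtract the measure of the heavy $z$-discs of level at most $t$, which does not depend on $a,a'$, and let $t\to\infty$. Do the same for $w$, and sum over $v$. By the product formula,
$$c_0:=G(a,a')-\Lambda\{H\text{ heavy}:\{a,a'\}\not\subset H\}$$
does not depend on the pair. Inclusion–exclusion gives (7).

We also have $c_0\le G(a,a')\le c_0+J(a)+J(a')$. Averaging over pairs and using (3) gives $c_0\le W_0\le c_0+8W_\infty$. This proves (8). ∎

### Circles

Fix $v$ and $(x,F)$. Write
$$A_a=\log|z_a-z_x|_v,\qquad B_a=\log|w_a-w_x|_v.$$
The sum $A_a+B_a$ is constant on $F$. Choose a median $m$ of $A$ on $F$, so that each of $A\le m$ and $A\ge m$ holds on at least half of $F$. Define $m'$ by $A_a+B_a=m+m'$ on $F$. Then $m'$ is a median of $B$.

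Let $r(b)=r_x(b)$ and $r'(b)=r'_x(b)$ be the thresholds at $x$ of the property $\mu\ge b$, in the coordinates $z$ and $w$. For $2/n\le b\le1/2$ put
$$e_b=\lambda_v\{H\ni x:\ \mu(H)<b,\ |H\cap F|\ge|F|/2\},$$
$$j_b(a)=\lambda_v\{H\not\ni a:\ \mu(H)\ge1-b\}.$$
The $q$-expectation of $e_b$ is at most $4\int_{\mu(H)<b}q(H^3)\,d\lambda_v$. So (6) and (D4) give
$$(r(b)-m)_++(r'(b)-m')_+\le e_b+O(\iota_v),\qquad \mathbb E\,e_b\ll b^\varepsilon W_v,\tag{9}$$
$$r(1-b)-r(b)\ll b^{-2}W_v,\qquad r'(1-b)-r'(b)\ll b^{-2}W_v,\tag{10}$$
$$(A_y-r(1-b))_++(B_y-r'(1-b))_+\le j_b(y)+O(\iota_v).\tag{11}$$

### Bisectors

Reflection in a rich line $\ell$ is anti-holomorphic. So there is an invertible affine map $\varphi_\ell$ with $\varphi_\ell(z_a)=w_{a'}$ whenever $a'$ is the mirror image of $a$. Its coefficients lie in $K$. For a triple with bisector $\ell$,
$$\varphi_\ell(z_x)=w_x,\qquad\varphi_\ell(z_y)=w_{y'},\qquad\varphi_\ell(z_{y'})=w_y.$$
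The map $\varphi_\ell$ takes $z$-discs to $w$-discs and preserves $\lambda_v$, $\alpha_\ell$ and $\beta_\ell$. It shifts levels by $\sigma=\log|\text{slope of }\varphi_\ell|_v$, and
$$\sigma=B_{y'}-A_y=m+m'-A_y-A_{y'}.\tag{12}$$

## 4. The two measures of a bisector nearly agree

Call a disc $H$ *bad for $\ell$* if $|\alpha_\ell(H)-\beta_\ell(H)|>\tau$. Let $E_v(\ell)$ be the $\lambda_v$-measure of these discs, and put $\bar E_v=\mathbb E\,E_v(\ell)$.

**Lemma 5.** $\sum_v\omega_v\bar E_v\le\gamma^2W$.

*Proof.* Put $b=\gamma^{20/\varepsilon}$ and $\kappa=b^3$. For large $M$ we have $2/L\le\kappa\le\tau$ and $\kappa^{-2}/L\le\gamma^{20}$. Abbreviate $\alpha=\alpha_\ell(H^*)$ and $\beta=\beta_\ell(H^*)$. We first show that
$$\mathbb E\int_{\alpha<\kappa}\alpha\beta\,d\lambda_v\ll\gamma^{20}W_v.\tag{13}$$

Heavy discs contribute at most $\kappa\int_{\rm heavy}p(y\notin H)\,d\lambda_v\le\kappa W_v$.

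Light $z$-discs contribute the expected measure of those light $z$-discs that contain $x,y$ and have $\alpha_\ell(H)<\kappa$. Let $g$ be the measure of all light $z$-discs containing $x,y$. By (D4), $g\le(r(\frac12)-A_y)_++O(\iota_v)$. Moreover,
$$r(\tfrac12)-A_y=(r(\tfrac12)-m)+(r'(\tfrac12)-m')+(B_y-r'(\tfrac12)).$$
So (9)–(11) give
$$g\le e_b+j_{1/2}(y)+Cb^{-2}W_v.$$

Condition on $(\ell,y)$, so that $x$ has law $\alpha_\ell$. Apply (D3) at $z_y$, with $t$ the threshold of the property $\alpha_\ell\ge\kappa$. Outside a family of measure $O(\iota_v)$, all $z$-discs $H\ni y$ with $\alpha_\ell(H)<\kappa$ lie in a single open disc $\Omega$ with $\alpha_\ell(\Omega)<\kappa$. The exceptional family contributes $O(\kappa\iota_v)$. The remaining discs contribute at most
$$\mathbb E[g\,1_{x\in\Omega}]\le\mathbb E\,e_b+\kappa\big(\mathbb E\,j_{1/2}(y)+Cb^{-2}W_v\big)\ll(b^\varepsilon+b)W_v.$$
Light $w$-discs are treated in the same way. This proves (13).

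Let $\alpha_2$ be the probability that two distinct random points of $X_\ell$ both lie in $H^*$. Define $\beta_2$ in the same way from $Y_\ell$. The sets $X_\ell$ and $Y_\ell$ are disjoint, so (7) gives
$$\int(\alpha_2+\beta_2-2\alpha\beta)\,d\Lambda=0.$$
Since $\ell$ is rich, $\alpha_2\ge\alpha^2-\alpha/L$ and $\beta_2\ge\beta^2-\beta/L$. Therefore
$$\alpha_2+\beta_2-2\alpha\beta\ \ge\ \tfrac12\tau^2\,1_{H\text{ bad}}-2\alpha\beta\,1_{\alpha<\kappa}-\tfrac2L\,1_{\alpha\ge\kappa}.$$
Indeed, if $\alpha\ge\kappa$, the left side is at least $(\alpha-\beta)^2-2/L$. If $\alpha<\kappa$ and $H$ is bad, then $\beta>\tau$, so $\beta_2\ge\tau^2/2$.

By (7) again,
$$\mathbb E\,\Lambda\{\alpha\ge\kappa\}\le2\kappa^{-2}\,\mathbb E\!\int\alpha_2\,d\Lambda=2\kappa^{-2}(c_0+2\,\mathbb EJ(x))\ll\kappa^{-2}W.$$
Integrating the pointwise inequality and using (13), we get $\sum_v\omega_v\bar E_v\ll\tau^{-2}\gamma^{20}W=\gamma^6W$. ∎

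## 5. Rigidity at each place

**Lemma 6.** *Fix $v$. With $p$-probability at least $1-\eta^3$, the four numbers*
$$r(\gamma),\qquad r(\gamma^4),\qquad r'(\gamma)-\sigma,\qquad r'(\gamma^4)-\sigma$$
*lie in an interval of length $O((E_v(\ell)+\iota_v)/\varepsilon)$.*

*Proof.* Let $b\in[\gamma^5,\gamma^{1/3}]$.

*Step 1: small neighbourhoods of the apex.* Put
$$U_x=\{a\in P:A_a<r(b)-5\iota_v\},\qquad V_x=\{a\in P:B_a<r'(b)-5\iota_v\}.$$
Both sets contain $x$. We claim that
$$q(y,y'\in U_x)\ll b^{1+\varepsilon},\qquad q(y,y'\in V_x)\ll b^{1+\varepsilon}.\tag{14}$$
It suffices to treat $U_x$. At a finite place, the distinct sets $U_x$ partition $P$ into sets of $\mu$-measure less than $b$. Summing (2) over them gives the claim.

At an archimedean place put $\rho(a)=e^{r_a(b)}$. This is a $1$-Lipschitz function of $z_a$. Let $\mathcal W$ be the family of $z$-discs $H$ that meet $P$ and whose radius lies in $[\rho(a)/100,\rho(a)/10]$ for every point $a$ of $P$ in $H$. Each such disc has $\mu(H)<b$, and $\int_{\mathcal W}\mu(H)\,d\lambda_v\le\log10$ by (D1).

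Consider the discs with radius in $[\rho(x)/50,\rho(x)/20]$ and centre within $\rho(x)/100$ of $z_x$. They contain $U_x$, they belong to $\mathcal W$, and their measure is a positive absolute constant. Hence
$$q(y,y'\in U_x)\ll\int_{\mathcal W}q(H^3)\,d\lambda_v\ll b^{1+\varepsilon}.$$
This proves (14).

*Step 2: three comparisons.* Let $r_-(b)$ and $r_+(b)$ be the minimum and maximum of $r(b)$ and $r'(b)-\sigma$. Let $t(c)$ be the threshold at $x$ of the property $\alpha_\ell\ge c$, in the coordinate $z$. In the coordinate $w$ this threshold is $t(c)+\sigma$.

Put $\delta=\varepsilon/3$ and $\Delta=E_v(\ell)+C\iota_v$. We claim that each of the following fails with probability $O(b^\delta)$:
$$\text{(a) } t(b^{1+\delta})\le r_-(b),\qquad \text{(b) } r_-(b)\le t(b^{1+2\delta})+\Delta,\qquad \text{(c) } r_+(b)\le t(b^{1/2})+\Delta.$$

For (a), fix $\ell$ and consider the points $x\in X_\ell$ with $\alpha_\ell(D(z_x,r_x(b)))<b^{1+\delta}$. Cover them by a subfamily of these discs with bounded overlap. Use Besicovitch's theorem at an archimedean place, and the maximal discs at a finite place. Each disc has $\mu\ge b$, so the subfamily has $O(1/b)$ members. The points in question therefore have $\alpha_\ell$-measure $O(b^\delta)$. The same argument applies to $w$, and (a) follows.

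For (b), by (12) the event $A_y<r_-(b)-5\iota_v$ says that $y\in U_x$ and $y'\in V_x$. By (4) and (14), it has probability $O(b^{1+\varepsilon})$. Given $(\ell,x)$, the point $y$ has law $\beta_\ell$. So by Markov's inequality, except with probability $O(b^\delta)$,
$$\beta_\ell\{a:A_a<r_-(b)-5\iota_v\}\le\tfrac12b^{1+2\delta}.$$
In that case the threshold at $x$ of the property $\beta_\ell>\frac12b^{1+2\delta}$ is at least $r_-(b)-5\iota_v$. Every disc with $\alpha_\ell\ge b^{1+2\delta}$ and $\beta_\ell\le\frac12b^{1+2\delta}$ is bad, because $\frac12b^{1+2\delta}\ge\frac12\gamma^6>\tau$. Now (D4) gives (b).

For (c), the event $A_y<r_+(b)-5\iota_v$ says that $y\in U_x$ or $y'\in V_x$. By (14), and by (4) with one of the sets equal to $P$, it has probability $O(b^{(1+\varepsilon)/2})$. Repeat the argument for (b), with $b^{1/2}$ in place of $b^{1+2\delta}$. The failure probability is $O(b^{\varepsilon/2})$.

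*Step 3: iteration.* Put $c_1=\gamma^{1/2}$ and $c_{i+1}=c_i^{(1+2\delta)/(1+\delta)}$. Let $I$ be the first index with $c_I\le\gamma^5$. Then $I\ll1/\varepsilon$.

For $i<I$, comparisons (a) and (b) with $b=c_i^{1/(1+\delta)}$ give $t(c_i)\le t(c_{i+1})+\Delta$. Use also (c) with $b=\gamma$ and (a) with $b=\gamma^4$. Since $c_I\le\gamma^{4(1+\delta)}$, we obtain
$$r_+(\gamma)\le t(c_1)+\Delta\le t(c_I)+I\Delta\le r_-(\gamma^4)+I\Delta.$$
The four numbers all lie in $[r_-(\gamma^4),r_+(\gamma)]$.

Every value of $b$ used lies in $[\gamma^5,\gamma^{1/3}]$. So the total failure probability is $O(\gamma^{\varepsilon/9}/\varepsilon)=O(\eta^{M/9}/\varepsilon)$, which is at most $\eta^3$. ∎

At an archimedean place, the jump from mass $\gamma^4$ to mass $\gamma$ over a short range of levels forces $W_v$ to be large. This will make all the errors $O(\iota_v)$ negligible.

**Lemma 7.** $W\ge1/\gamma$.

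*Proof.* Suppose not. The archimedean weights sum to $1$. So by Lemma 5 and Markov's inequality, some archimedean $v$ has $W_v\le3/\gamma$ and $\bar E_v\le3\gamma$.

By Lemma 6, there is $R=O(1/\varepsilon)$ with $R\ge1$ such that the set
$$Q=\{a\in P:r_a(\gamma)\le r_a(\gamma^4)+R\}$$
satisfies $p(x\in Q)\ge1/2$. By (5), $\mu(Q)\ge e^{-O(1/\varepsilon)}$.

Let $D$ be a smallest $z$-disc with $\mu(D)\ge1-\gamma$, and let $t_0$ be its level. Remove from $Q$ the points with $r_a(\gamma^4)\ge t_0-R-3$, and call the remainder $Q'$. We can cover $D$ by $e^{O(1/\varepsilon)}$ sets of diameter less than $e^{t_0-R-3}$. Any of these sets that contains a removed point has $\mu<\gamma^4$. So the removed points have measure at most $\gamma+e^{O(1/\varepsilon)}\gamma^4$. As $\gamma=e^{-M^2/\varepsilon^2}$, we still have $\mu(Q')\ge e^{-O(1/\varepsilon)}$.

Let $\mathcal F$ consist of the $z$-discs that, for some $a\in Q'$, contain $a$ and have level in $[r_a(\gamma^4)-2,\ r_a(\gamma^4)-1]$. Each has $\mu(H)<\gamma^4$. By (D1), $\int_{\mathcal F}\mu(H)\,d\lambda_v\ge\mu(Q')$. Hence
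$$\lambda_v(\mathcal F)\ge\gamma^{-4}e^{-O(1/\varepsilon)}.$$

Raise the level of every disc of $\mathcal F$ by $R+3$, keeping its centre. This multiplies the measure of the family by $e^{-2(R+3)}$. Each new disc contains $D(z_a,r_a(\gamma))$ for the corresponding $a$, and has level less than $t_0$. So it satisfies $\gamma\le\mu<1-\gamma$. By (6),
$$\gamma^{-4}e^{-O(1/\varepsilon)}\ll\gamma^{-2}W_v\ll\gamma^{-3}.$$
This is false for large $M$. ∎

## 6. The contradiction

Call a disc *huge* if $\mu(H)\ge1-\eta$. Recall that $\theta=\eta^{\varepsilon/4}$.

**Lemma 8.** $\displaystyle\sum_v\omega_v\,\mathbb E\,j_\eta(y)=\int_{\rm huge}p(y\notin H)\,d\Lambda\ll\theta W.$

*Proof.* Fix $v$. We bound the expected measure of the huge $z$-discs $H$ that miss $y$. The $w$-discs are treated in the same way, using $\varphi_\ell^{-1}$.

*Case 1: $\varphi_\ell H$ is heavy.* Since $y\notin H$ exactly when $y'\notin\varphi_\ell H$, these discs have measure at most $\min\{j_\eta(y),j_{1/2}(y')\}$. Put
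$$Q_t=\{a:j_\eta(a)>t\}\ \subset\ Q'_t=\{a:j_{1/2}(a)>t\}.$$
Take a smallest huge disc in each coordinate. Every huge disc of that coordinate meets it. So by (D2), a point lying in both chosen discs has $j_\eta\le C\iota_v$. Thus $\mu(Q_t)\le2\eta$ for $t>C\iota_v$. By (5) and (3),
$$\begin{aligned}
\mathbb E\min\{j_\eta(y),j_{1/2}(y')\}&\le C\iota_v+\int_{C\iota_v}^\infty p(y\in Q_t,\ y'\in Q'_t)\,dt\\
&\ll\iota_v+\eta^{\varepsilon/2}\int_0^\infty\mu(Q'_t)\,dt\ \ll\ \iota_v+\theta^2W_v.
\end{aligned}$$

*Case 2: $\varphi_\ell H$ is light.* We must bound $\mathbb E\int\beta_\ell(H^c)\,d\lambda_v$ over these discs. Bad discs contribute at most $\bar E_v$. Suppose that $H$ is not bad, and note that $\tau\le\theta$.

If $\beta_\ell(H^c)\le2\theta$, then $p(x,y,y'\in\varphi_\ell H\mid\ell)\ge1-7\theta\ge1/2$. Change variables to $H'=\varphi_\ell H$. By (6), these discs contribute at most
$$4\theta\int_{\rm light}p(H'^3)\,d\lambda_v\ll\theta W_v.$$

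If $\beta_\ell(H^c)>2\theta$, then $\alpha_\ell(H^c)\ge\theta$, so $\beta_\ell(H^c)\le\theta^{-1}p(x,y\in H^c\mid\ell)$. By (5) and (3), these discs contribute
$$\ll\theta^{-1}\int_{\rm huge}\mu(H^c)^{1+\varepsilon/2}\,d\lambda_v\ll\theta^{-1}\eta^{\varepsilon/2}W_v=\theta W_v.$$

The total at $v$ is $O(\iota_v+\bar E_v+\theta W_v)$. Sum over $v$ and apply Lemmas 5 and 7. ∎

Let $f(H)$ be the $p$-probability that $H$ contains exactly two of $x,y,y'$.

**Lemma 9.** $\displaystyle\int f(H)\,d\Lambda\ll\theta W.$

*Proof.* Fix $v$, and put $\Delta_v=C(\eta^{-3}\bar E_v+\iota_v)/\varepsilon$. By Lemma 6 and Markov's inequality,
$$|\sigma-r'(\gamma)+r(\gamma)|\le\Delta_v$$
with $p$-probability at least $1-2\eta^3$. Use (12), and recall that $p$ is $q$ conditioned on an event of probability at least $1-3/L$. It follows that, with $q$-probability at least $1-3\eta^3$, the sum $A_y+A_{y'}$ is within $\Delta_v$ of a number depending only on $(x,F)$.

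Draw a third independent uniform point $y''\in F$, and compare the pairs $(y,y'')$ and $(y',y'')$. This gives $q(|A_y-A_{y'}|>2\Delta_v)\le6\eta^3$. Since $m$ is a median,
$$q(|A_y-m|>2\Delta_v)\le12\eta^3.\tag{15}$$

If $A_y\ge m$, cut the interval $[m,A_y]$ at $r(\eta)$ and $r(1-\eta)$. Otherwise $|A_y-m|=B_y-m'$, and we cut $[m',B_y]$ at $r'(\eta)$ and $r'(1-\eta)$. In both cases (9)–(11) give
$$|A_y-m|\le e_\eta+\min\{|A_y-m|,\ C\eta^{-2}W_v\}+j_\eta(y)+O(\iota_v).$$
By (9) and (15),
$$\mathbb E|A_y-m|\ll\eta^\varepsilon W_v+\Delta_v+\eta W_v+\mathbb E\,j_\eta(y).$$
Lemmas 5 and 7 give $\sum_v\omega_v\Delta_v\ll\varepsilon^{-1}(\eta^{-3}\gamma^2+\gamma)W\ll\theta W$. With Lemma 8 and the symmetry in $y,y'$, we conclude that
$$\sum_v\omega_v\,\mathbb E|A_y-A_{y'}|\ll\theta W.\tag{16}$$

Now fix a triple in the support of $p$. Put $A''=\log|z_y-z_{y'}|_v$ and $A^*=\max\{A_y,A_{y'},A''\}$. By (D4), the $z$-discs containing exactly two of the three points have $\lambda_v$-measure at most
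$$3A^*-A_y-A_{y'}-A''+O(\iota_v).$$
The triangle inequality gives $A^*\le\frac12(A_y+A_{y'})+\frac12|A_y-A_{y'}|+\iota_v$. By the product formula, each of $A_y,A_{y'},A''$ has weighted sum zero over the places. So these discs have $\Lambda$-measure at most
$$\tfrac32\sum_v\omega_v|A_y-A_{y'}|+O(1).$$
The same bound holds for $w$-discs, since $|B_y-B_{y'}|=|A_y-A_{y'}|$. Take expectations, and apply (16) and Lemma 7. ∎

**End of the proof of (1).** Put $\tilde f(H)=f(H)+p(H\text{ is bad for }\ell)$. By Lemmas 5 and 9,
$$\int\tilde f\,d\Lambda\ll\theta W.$$
We claim that every disc with $\eta\le\mu(H)<1-\eta$ satisfies
$$\mu(H^*)^2\ll\tilde f(H),\qquad\text{and}\qquad\nu(H^c)\ll\tilde f(H)\ \text{ if $H$ is heavy}.\tag{17}$$

Write $\xi=\mu(H^*)\in[\eta,\frac12]$. By (2), the triple meets both $H$ and $H^c$ with probability at least $2\xi(1-\xi)-3/L\ge\xi/2$.

Put $u_\ell=\min\{\alpha_\ell(H),\alpha_\ell(H^c)\}$, and suppose that $H$ is not bad for $\ell$. Given $\ell$, the triple meets both sides with probability at most $3u_\ell+2\tau$. Also,
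$$p(\text{exactly two points lie in }H\mid\ell)\ge\beta_\ell(H)\,u_\ell\ge u_\ell^2-\tau.\tag{18}$$
Indeed, once $y\in H$ and $y'$ are fixed, one of the events $x\in H$ and $x\notin H$ puts exactly two points in $H$.

Averaging over $\ell$ and applying Cauchy–Schwarz gives $\xi^2\ll\tilde f(H)+\tau$. Since $\tau\le\eta^3\le\eta\xi^2$, the last term can be absorbed. This proves the first part of (17).

For the second part, let $H$ be heavy and not bad for $\ell$.

- If $\alpha_\ell(H)\ge1/10$, then $\beta_\ell(H)u_\ell\gg\alpha_\ell(H^c)$. So $\alpha_\ell(H^c)+\beta_\ell(H^c)$ is at most $\tau$ plus a constant times the probability in (18).
- If $\alpha_\ell(H)<1/10$, then all three points lie in $H^c$ with conditional probability at least $1/2$.

Averaging over $\ell$ and using (2), we get $\nu(H^c)\ll\tilde f(H)+\tau+\xi^2\ll\tilde f(H)$. This proves (17).

For every disc, $p(x\notin H)\le f(H)+2p(y\notin H)$. Apply this and Lemma 8 to the huge discs, and apply (17) to the other heavy discs. We obtain
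$$W_\infty\ll\theta W.$$

Next, $p(x,y\in H)\le f(H)+p(H^3)$. Bound $p(H^3)$ by (6) when $\mu(H)<\eta$, and by (2) and (17) for the other light discs. This gives
$$\mathbb E\,G(x,y)=\int_{\rm light}p(x,y\in H)\,d\Lambda\ll\theta W.$$
So $W_0\ll\theta W$ by (8). Finally, $1\le\gamma W$ by Lemma 7. Altogether,
$$W=1+W_0+W_\infty\ll\theta W=e^{-M/4}W.$$
The implied constant is independent of $M$, and $1\le W<\infty$. For large $M$ this is a contradiction. This proves (1), and with it Theorems 1 and 2 and Corollary 3. ∎
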